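\documentclass[12pt,leqno,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sD}{\mathscr{D}}
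\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The Rayleigh-Taylor instability for curved interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two perfect incompressible fluids under gravity, initially at rest and separated by a closed connected interface of class $C^{1,\alpha}$. Unless the interface is horizontal with the heavy fluid below, we construct, for a short time, infinitely many bounded weak solutions which mix the fluids in a layer of width proportional to $t^2$, are potential flows outside this layer, and satisfy the local energy equality. This holds in every dimension and for every Atwood number, and the growth rates of the two edges of the layer can be prescribed freely. We also show that no admissible weak solution mixes the bulk of the fluids faster than quadratically.
\end{abstract}

\section{Introduction}

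We investigate the onset of turbulent mixing between two ideal fluids of densities $\rho_+>\rho_->0$ when the interface between them is not flat. The fluids obey the inhomogeneous incompressible Euler equations
\begin{align}\label{eq:euler}
\begin{split}
\partial_t(\rho v)+\divv(\rho v\otimes v)+\nabla p&=-\rho ge_n,\\
\divv v&=0,\\
\partial_t\rho+\divv(\rho v)&=0
\end{split}
\end{align}
with $g>0$ and impermeable walls. Unless stated otherwise, $\Omega$ is a smooth bounded domain in $\R^n$ or a periodic channel $\T^{n-1}\times(-L,L)$, and $n\ge2$. We also impose the local energy balance
\begin{equation}\label{eq:energy}
\partial_tE+\divv\big((E+p)v\big)=-D,\qquad E=\tfrac12\rho|v|^2+\rho gx_n,
\end{equation}
with a dissipation $D\ge0$.

Let $\Gamma\subset\Omega$ be a compact connected $C^{1,\alpha}$ hypersurface without boundary, $\alpha\in(0,1)$, which separates $\Omega$ into two open sets $\Omega_\pm$. It may be a graph, an overturned interface, or the boundary of a bubble or drop. The initial data are
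\begin{equation}\label{eq:data}
v_0=0,\qquad \rho_0=\rho_\pm\ \text{ in }\Omega_\pm .
\end{equation}
We call them \emph{stably stratified} if $\Omega_+=\Omega\cap\{x_n<c\}$ for some $c$. Let $N$ be the unit normal of $\Gamma$ pointing into $\Omega_+$, and $d$ the signed distance to $\Gamma$, positive in $\Omega_+$. The initial pressure $p_0\in H^1(\Omega)$ and the initial acceleration $a$ are determined by
\begin{equation}\label{eq:p0}
a=-\rho_0^{-1}\nabla p_0-ge_n,\qquad \int_\Omega a\cdot\nabla\psi\,dx=0\quad\text{for all }\psi\in H^1(\Omega).
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that the data \eqref{eq:data} are not stably stratified, and let $c_\pm:\Gamma\to(0,\infty)$ be arbitrary H\"older continuous functions. Then there are $T,C>0$, an open set $\sU\subset\Omega\times(0,T)$ and infinitely many bounded weak solutions $(\rho,v,p)$ of \eqref{eq:euler}--\eqref{eq:data} with $D=0$, $\rho\in\{\rho_-,\rho_+\}$ and $|v|\le Ct$ a.e., such that
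\begin{enumerate}[(i)]
\item the slice $\sU(t)$ is a layer between two smooth hypersurfaces, on which
\[
d(x)=\tfrac12\,(a\cdot N\pm c_\pm)(s)\,t^2+o(t^2),\qquad s\in\Gamma\text{ a point nearest to }x;
\]
\item on either side of the layer, $v$ is a smooth potential flow and $\rho$ is the corresponding constant $\rho_\pm$;
\item in every open ball $B\subset\sU$, each of the two fluids occupies a set of positive measure.
\end{enumerate}
The same holds with $D=\beta t\one_{\sU}$ for every sufficiently small $\beta>0$.
\end{theorem}

The hypothesis cannot be removed, and the quadratic law is optimal.

\begin{theorem}\label{thm:upper}
There are $C,t_0>0$ such that every admissible weak solution of \eqref{eq:euler}, \eqref{eq:data} satisfies, for a.e. $t<t_0$,
\[
\|v(t)-ta\|_{L^2(\Omega)}\le Ct^2,\qquad \int_\Omega|\rho(x,t)-\rho_0(x)|\,|d(x)|\,dx\le Ct^4 .
\]
For stably stratified data the only admissible weak solution is $(\rho_0,0)$.
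\end{theorem}

The notions of solution are given in Definition \ref{def:weak}.

Mixing solutions of \eqref{eq:euler} were first constructed by Gebhard, Kolumb\'an and Sz\'ekelyhidi \cite{GKS}. They treat the flat interface in a rectangle for Atwood numbers $\cA=\frac{\rho_+-\rho_-}{\rho_++\rho_-}$ above $0.845$, obtain the global energy inequality, and ask about other growth rates. The strongest previous result that we know is due to Gebhard and Kolumb\'an \cite{GK}. For the flat interface in a periodic channel, $n=2,3$ and every $\cA$, they construct locally dissipative solutions with mixing zone $-\frac{\lambda\cA gt^2}{1+\cA}<x_n<\frac{\lambda\cA gt^2}{1-\cA}$, where $0<\lambda<\frac12$. As $\lambda\to\frac12$ these saturate the bound of Kalinin, Menon and Wu \cite{KMW} on the release of potential energy. For the Boussinesq approximation see \cite{GKB,KO}. All these works concern the flat interface.

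Theorem \ref{thm:main} removes flatness and gives exact local conservation of energy. It also shows that the energy balance puts no restriction on the quadratic growth rates of the edges; this is new for the flat interface too, see Corollary \ref{cor:flat}. There is no conflict with \cite{KMW} or Theorem \ref{thm:upper}, since a fast edge carries only a small fraction of the invading fluid.

Curved interfaces have been treated for the Muskat problem \cite{CCF,CFM,FS,LM,NS} and, by Mengual and Sz\'ekelyhidi \cite{MS}, for planar vortex sheets in a homogeneous fluid. From these works we take the picture of a subsolution which is an exact solution outside a thin layer, and from \cite{FS,NS} the use of piecewise constant density profiles. The convex integration follows De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}, with the energy flux as an unknown as in \cite{GK}.

Three further ingredients are needed. First, a curved interface develops shear, and drag between the two phases releases energy from it. Second, parts of $\Gamma$, such as the bottom of a bubble, release no energy and have to be supplied from elsewhere. The flux required for this is of order $t$, while velocities of order $t$ only carry a flux of order $t^3$. We produce it by letting the pressure oscillate (Lemma \ref{lem:pressure}). Third, we absorb errors in the force balance by redistributing mass and momentum inside the layer (Lemma \ref{lem:glue}). For this reason a leading order approximation is enough, and so is $C^{1,\alpha}$ regularity.

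For curved interfaces our result is local in time, and we do not determine the best constant in Theorem \ref{thm:upper}.

Section \ref{sec:results} states a convex integration theorem and an existence theorem for subsolutions, which together give Theorem \ref{thm:main}. The first is proved in Sections \ref{sec:tartar} and \ref{sec:baire}, the second in Section \ref{sec:sub}. Section \ref{sec:upper} contains the proof of Theorem \ref{thm:upper}.

\section{Statement of results}\label{sec:results}

Throughout, $\tau=t^2/2$, $[\rho]=\rho_+-\rho_-$ and $\sigma=\rho_-^{-1}-\rho_+^{-1}$.

\begin{definition}[Weak solutions]\label{def:weak}
A pair $(\rho,v)$ with $\rho\in\{\rho_-,\rho_+\}$ a.e. and $v\in L^2(\Omega\times(0,T))$ is a weak solution if
\begin{gather*}
\iint\rho v\cdot\partial_t\Phi+\rho v\otimes v:\nabla\Phi-g\rho\Phi_n=0,\qquad \iint v\cdot\nabla\psi=0,\\
\iint\rho\,\partial_t\psi+\rho v\cdot\nabla\psi+\int\rho_0\psi(\cdot,0)=0
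\end{gather*}
for all $\psi,\Phi\in C_c^\infty(\overline\Omega\times[0,T))$ with $\Phi$ divergence-free and tangent to $\partial\Omega$. It is \emph{admissible} if $\int E(x,t)\,dx\le\int\rho_0gx_n\,dx$ for a.e. $t$.

A bounded triple $(\rho,v,p)$ is a weak solution \emph{with dissipation $D$} if, in addition, the first identity holds for all tangent $\Phi$ with $\rho v\otimes v+p\id$ in place of $\rho v\otimes v$, and
\[
\iint E\,\partial_t\psi+(E+p)v\cdot\nabla\psi-D\psi+\int\rho_0gx_n\psi(\cdot,0)=0 .
\]
\end{definition}

In contrast to \cite{GKS}, none of the test functions has to vanish near $\partial\Omega$. If $D\ge0$, the last identity implies admissibility.

As in \cite{GKS}, we remove gravity by the change of frame $y=x+\tau ge_n$, $w=v+gte_n$. The domain becomes $\sD=\{(y,t):y\in\sD(t),\ 0<t<T\}$ with $\sD(t)=\Omega+\tau ge_n$. We identify subsets of $\sD$ and of $\Omega\times(0,T)$. Consider the linear system
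\begin{equation}\label{eq:linear}
\partial_t\rho+\divv m=0,\quad \partial_tm+\divv\Pi=0,\quad \divv w=0,\quad \partial_te+\divv H=-D
\end{equation}
for $z=(\rho,w,m,\Pi,e,H)\in Z=\R\times\R^n\times\R^n\times\mathcal S^{n\times n}\times\R\times\R^n$, where $\mathcal S^{n\times n}$ denotes the symmetric matrices. The first two equations say that the symmetric matrix $U=\left(\begin{smallmatrix}\rho&m^T\\ m&\Pi\end{smallmatrix}\right)$ is divergence-free in $(t,y)$. We set
\[
p(z)=\tfrac1n(\tr\Pi-2e),\qquad\Sigma(z)=\Pi-p(z)\id,\qquad Q(z)=H-p(z)w .
\]
The \emph{pure states} are
\[
z[\rho,w,p]=\big(\rho,\ w,\ \rho w,\ \rho w\otimes w+p\id,\ \tfrac12\rho|w|^2,\ (\tfrac12\rho|w|^2+p)w\big),\qquad\rho\in\{\rho_-,\rho_+\}.
\]
For a pure state, the quantities $v$, $\rho v$, $\rho v\otimes v+p\id$, $E$ and $(E+p)v$ equal
\begin{equation}\label{eq:lab}
\begin{gathered}
w-gte_n,\qquad m-gt\rho e_n,\qquad \Pi-gt(m\otimes e_n+e_n\otimes m)+g^2t^2\rho\,e_n\otimes e_n,\\
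E=e-gtm_n+gy_n\rho,\qquad H-gt\Pi e_n+gy_nm-gtEe_n ,
\end{gathered}
\end{equation}
respectively. These expressions are affine in $z$ and transform \eqref{eq:linear} into \eqref{eq:euler}, \eqref{eq:energy}. We say that $z$ solves \eqref{eq:linear} \emph{with the initial and boundary conditions} if the identities of Definition \ref{def:weak} hold with the expressions \eqref{eq:lab}.

If $\rho=\theta\rho_++(1-\theta)\rho_-$ with $0<\theta<1$, there are unique $w_\pm\in\R^n$ and $R\in\mathcal S^{n\times n}$ with
\begin{equation}\label{eq:twophase}
\begin{gathered}
w=\theta w_++(1-\theta)w_-,\qquad m=\theta\rho_+w_++(1-\theta)\rho_-w_-,\\
\Sigma=\theta\rho_+w_+\otimes w_++(1-\theta)\rho_-w_-\otimes w_-+R .
\end{gathered}
\end{equation}
Let $\cO$ be the open set of all $(\rho,w,m,\Sigma)$ with $0<\theta<1$ and $R$ positive definite.

\begin{definition}[Subsolutions]\label{def:sub}
A subsolution with mixing zone $\sU$, an open subset of $\sD$, is a bounded solution $z$ of \eqref{eq:linear} with the initial and boundary conditions such that, for some $C>0$,
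\begin{enumerate}[(i)]
\item a.e. outside $\sU$, $z$ is a pure state with $|w|\le Ct$;
\item on an open set $\sV\subset\sU$ of full measure, $z$ is continuous, $|H|\le Ct$, and the tuple $(\rho,w/t,m/t,\Sigma/t^2)$ stays in a compact subset of $\cO$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:ci}
Let $\Omega$ be any bounded domain or a periodic channel, and let $z$ be a subsolution with dissipation $D$ and mixing zone $\sU\ne\emptyset$. Then there are infinitely many bounded weak solutions with dissipation $D$ and $|v|\le C't$ which agree with $z$ outside $\sU$ and have property (iii) of Theorem \ref{thm:main}. A sequence of their pure states converges to $z$ weakly in $L^2$.
\end{theorem}

We now describe the subsolutions. By the Schauder estimate recalled in Section \ref{sec:outer}, $p_0\in C^{1,\alpha}(\overline{\Omega_\pm})$. The transmission conditions show that the two traces of its gradient on $\Gamma$ have the form
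\[
-\nabla p_0=\rho_\pm\gamma N+G,\qquad G\perp N .
\]
Here $\gamma=a\cdot N+gN_n$ is the effective gravity. The jump of $a$ across $\Gamma$ is $-\sigma G$, so $G$ measures the shear.

\begin{definition}[Profiles]\label{def:profile}
A profile consists of finitely many H\"older functions on $\Gamma$,
\[
-c_-=\lambda_{q_-}<\dots<\lambda_0=0<\dots<\lambda_{q_+}=c_+,\qquad \theta_q\in(0,1),\quad k_q\in\R\quad(q_-<q\le q_+).
\]
Put $(\theta,k)(s,\lambda)=(\theta_q,k_q)(s)$ for $\lambda_{q-1}(s)<\lambda<\lambda_q(s)$, and $(\theta,k)=(\one_{\lambda>0},0)$ outside $[-c_-,c_+]$. We require that $\tilde\theta=\theta-\one_{\lambda>0}$ satisfies $\int\tilde\theta\,d\lambda=0$ for every $s$.
\end{definition}

The function $F=\int_{-\infty}^\lambda\tilde\theta-\lambda\tilde\theta$ is constant in $\lambda$ on each step and vanishes outside $[-c_-,c_+]$. It is the flux with which the two fluids pass through each other, while $k$ measures the tangential drag. Define
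\begin{equation}\label{eq:J}
\begin{gathered}
\cJ(s)=\int_{-c_-}^{c_+}\Big([\rho]\gamma F+3\sigma k|G|^2-4e_{\rm rel}\Big)\,d\lambda,\\
e_{\rm rel}=\frac{(\rho_+|F|+|kG|)^2}{2\rho_+\theta}+\frac{(\rho_-|F|+|kG|)^2}{2\rho_-(1-\theta)} .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:sub}
Suppose that a profile and a number $\beta\ge0$ satisfy
\begin{equation}\label{eq:criterion}
\int_\Gamma\cJ>\beta\int_\Gamma(c_++c_-).
\end{equation}
Then for some $T>0$ there is a subsolution with $D=\beta t\one_\sU$ and with properties (i), (ii) of Theorem \ref{thm:main}. Its mixing zone consists of sublayers, and in the $q$-th of them the density approaches $\theta_q\rho_++(1-\theta_q)\rho_-$ uniformly as $t\to0$.
\end{theorem}

\begin{proposition}\label{prop:profile}
If the data are not stably stratified, then for all positive H\"older functions $c_\pm$ there is a profile with these edges and $\int_\Gamma\cJ>0$.
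\end{proposition}

Theorem \ref{thm:main} follows from Theorems \ref{thm:ci}, \ref{thm:sub} and Proposition \ref{prop:profile}. For the flat interface the construction is explicit and $T$ need not be small. This gives the following extension of \cite[Theorem 1.1]{GKS}.

\newtheorem{corollary}[theorem]{Corollary}
\begin{corollary}\label{cor:flat}
Let $\Omega=\Omega'\times(-L_-,L_+)$, where $\Omega'$ is $\T^{n-1}$ or a bounded Lipschitz domain, and let $\Omega_+=\Omega\cap\{x_n>0\}$. For all constants $c_\pm>0$ and all $T$ with $c_\pm T^2/2\le L_\pm$, the conclusions of Theorem \ref{thm:main} hold with $\sU=\{-c_-t^2/2<x_n<c_+t^2/2\}$ and $v=0$ outside $\sU$.
\end{corollary}

\section{The ingredients of the Tartar framework}\label{sec:tartar}

\subsection{Localized plane waves}

Let $\Lambda$ be the cone of all $\bar z\in Z$ for which there is $\eta=(c,\xi)\in\R\times\R^n$ with $\xi\ne0$ and
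\[
\bar U\eta=0,\qquad \bar w\cdot\xi=0,\qquad c\bar e+\bar H\cdot\xi=0 .
\]
By the \emph{homogeneous system} we mean \eqref{eq:linear} with $D=0$.

\begin{lemma}\label{lem:waves}
Let $\bar z\in\Lambda$, let $S$ be smooth and periodic with mean zero, and let $\chi\in C_c^\infty(\R^{1+n})$. There are smooth solutions $z_j$ of the homogeneous system, supported in $\operatorname{supp}\chi$, such that $z_j-\chi S(j\eta\cdot(t,y))\bar z\to0$ uniformly.
\end{lemma}

\begin{proof}
Let $S_1,S_2$ be periodic with $S_1'=S$ and $S_2'=S_1$, and evaluate them at $j\eta\cdot(t,y)$. With indices running over space and time and $X=(\bar e,\bar H)$, put
\begin{align*}
U_j^{ab}&=j^{-2}|\eta|^{-4}\big(\bar U^{ab}\eta^c\eta^d+\bar U^{cd}\eta^a\eta^b-\bar U^{ad}\eta^b\eta^c-\bar U^{cb}\eta^a\eta^d\big)\,\partial_c\partial_d(\chi S_2),\\
(e_j,H_j)^a&=j^{-1}|\eta|^{-2}\big(X^a\eta^b-X^b\eta^a\big)\,\partial_b(\chi S_1).
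\end{align*}
Define $w_j$ by the second formula with $\bar w$ and $\xi$ in place of $X$ and $\eta$, using only spatial indices. The matrix $U_j$ is symmetric, and all the divergences vanish by antisymmetry. Since $\bar U\eta=0$, $X\cdot\eta=0$ and $\bar w\cdot\xi=0$, the terms in which no derivative falls on $\chi$ give $\chi S\bar z$. The remaining terms are $O(1/j)$.
\end{proof}

\subsection{The convex hull at fixed pressure}

Let
\[
K_L=\big\{(\rho,w,\rho w,\rho w\otimes w,\tfrac12\rho|w|^2w):\rho\in\{\rho_-,\rho_+\},\ |w|\le L\big\}.
\]
The next lemma is a form of the unbounded relaxation computed in \cite{GK}.

\begin{lemma}\label{lem:hull}
Every compact subset of $\cO\times\R^n$ lies in $\operatorname{int}\conv K_L$ for some $L$.
\end{lemma}

\begin{proof}
We first show that each point of $\cO\times\R^n$ lies in some $\conv K_L$. Write its first four components as in \eqref{eq:twophase}. With probability $1-\theta$ take $(\rho_-,w_-)$, and with probability $\theta$ take $(\rho_+,w_++X)$, where $X$ is a finitely valued random vector with mean zero and covariance $C=R/(\theta\rho_+)$. This reproduces $(\rho,w,m,\Sigma)$. The mean of $\frac12\rho|w|^2w$ is $\frac12\theta\rho_+\mathbb E|X|^2X$ plus terms that do not depend on the choice of $X$. So it suffices to achieve $\mathbb E|X|^2X=b\xi$ for any $b\in\R$ and any unit vector $\xi$.

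Let $c=\lambda_{\min}(C)>0$. Let $Y$ have mean zero and take as its values the two roots of $Y^2-(b/c)Y-c=0$, so that $\mathbb EY^2=c$ and $\mathbb EY^3=b$. Then $X=X_1+Y\xi$ works, with $X_1$ symmetric, independent of $Y$ and of covariance $C-c\,\xi\otimes\xi$.

Finally, each point of the open set $\cO\times\R^n$ is interior to a simplex with vertices in that set. The lemma follows by compactness.
\end{proof}

For $L,t>0$ define
\begin{align*}
K(t)&=\{z[\rho,w,p]:|w|\le Lt,\ |p|\le L\},\\
\cW_0(t)&=\big\{z\in Z:|p(z)|<L,\ (\rho,w/t,m/t,\Sigma/t^2,Q/t^3)\in\operatorname{int}\conv K_L\big\}.
\end{align*}
Let $\cW(t)$ be the union of all segments $[z_1,z_2]$ with $z_1,z_2\in\cW_0(t)$ and $z_2-z_1\in\Lambda$. It contains $\cW_0(t)$. Both families are open in the variables $(t,z)$, as one sees for $\cW$ by translating the segment. They are bounded for $t<T$, and $\rho_-<\rho<\rho_+$ on them.

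\begin{lemma}\label{lem:segments}
For $z\in\cW_0(t)$ there is $\bar z\in\Lambda$ with $[z-\bar z,z+\bar z]\subset\cW_0(t)$ and $|\bar z|\ge\dist(z,K(t))/(2\dim Z)$.
\end{lemma}

\begin{proof}
Two pure states with equal pressures differ by an element of $\Lambda$: choose $\xi\perp w_2-w_1$ and $c=-\xi\cdot w_1$. Now we argue as in \cite{DS2}. On the hyperplane where the pressure equals $p(z)$, the map in the definition of $\cW_0(t)$ is an affine bijection. Hence $z=\sum\mu_iz_i$ is a convex combination of at most $\dim Z+1$ points of $K(t)$ with that pressure. Let $\mu_1$ be the largest weight, and let $j$ maximize $\mu_j|z_j-z_1|$. Then $z\pm\mu_j(z_j-z_1)$ are still convex combinations of the $z_i$, so $\bar z=\frac12\mu_j(z_j-z_1)$ has the required properties.
\end{proof}

\subsection{Transport of energy by pressure waves}

A state in $\cW_0(t)$ has $Q=O(t^3)$, whereas a subsolution only has $Q=O(t)$. One more lamination closes this gap.

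\begin{lemma}\label{lem:pressure}
If $z$ is a subsolution and $L$ is large enough, then $z(y,t)\in\cW(t)$ on $\sV$.
\end{lemma}

\begin{proof}
At a point of $\sV$ choose a unit vector $\xi\perp Q$. For $\epsilon>0$ define $\bar z$ by
\[
\bar\rho=\epsilon^3t^2,\quad\bar w=\epsilon Q,\quad\bar m=\epsilon t\xi,\quad\bar\Pi=\epsilon^{-1}\id,\quad\bar e=\epsilon t\,\xi\cdot w,\quad\bar H=\epsilon pQ+\epsilon^{-1}w .
\]
Then $\bar z\in\Lambda$, with $c=-1/(\epsilon^2t)$. Moreover $p(\bar z)=\epsilon^{-1}-\frac2n\bar e$ and $\Sigma(\bar z)=\frac2n\bar e\id$, so that
\[
Q(z\pm\bar z)=Q-p(\bar z)\bar w\pm\big(\bar H-p\bar w-p(\bar z)w\big)=\tfrac2n\bar e\,(\epsilon Q\pm w)=O(t^3).
\]
Passing from $z$ to $z\pm\bar z$ changes $(\rho,w/t,m/t,\Sigma/t^2)$ by $O(\epsilon)$, uniformly on $\sV$. Fix $\epsilon$ so small that this tuple stays in a compact subset of $\cO$. The pressures $p(z\pm\bar z)$ are bounded, so Lemma \ref{lem:hull} gives $z\pm\bar z\in\cW_0(t)$ for large $L$.
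\end{proof}

\section{Proof of Theorem \ref{thm:ci}}\label{sec:baire}

Fix $L$ as in Lemma \ref{lem:pressure}. Let $X_0$ be the set of maps $z+\varphi$ with values in $\cW(t)$ on $\sV$, where $\varphi\in C_c^\infty(\sV;Z)$ solves the homogeneous system. Let $X$ be the weak closure of $X_0$ in $L^2$. It is nonempty, compact and metrizable. If $z'\in X$, then $z'-z$, extended by zero, solves the homogeneous system in all of space-time. Hence $z'$ solves \eqref{eq:linear} with the initial and boundary conditions.

\begin{lemma}\label{lem:perturb}
There is $c_0>0$ such that for every $z'\in X_0$ and $\epsilon>0$, each weak neighbourhood of $z'$ contains
\begin{enumerate}[(a)]
\item some $z''\in X_0$ with $|\sV\cap\{z''\notin\cW_0(t)\}|<\epsilon$;
\item some $z''\in X_0$ with $\|z''-z'\|_{L^2}^2\ge c_0\int_{\sV\cap\{z'\in\cW_0(t)\}}\dist(z',K(t))^2-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
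(a) At each point of $\sV$ choose $\bar z\in\Lambda$, possibly zero, and $b_1,b_2>0$ such that $z'-b_1\bar z$ and $z'+b_2\bar z$ belong to $\cW_0(t)$. By continuity, on all small balls around that point a fixed neighbourhood of these two states lies in $\cW_0(t)$, and a fixed neighbourhood of the segment between them lies in $\cW(t)$. By Vitali's theorem, finitely many disjoint such balls cover $\sV$ up to an arbitrarily small measure.

In each ball add the waves of Lemma \ref{lem:waves}. Choose $0\le\chi\le1$ equal to $1$ on most of the ball, and $S$ with values in $[-b_1,b_2]$ and equal to $-b_1$ or $b_2$ on most of its period. For large $j$ this gives (a).

(b) Repeat the construction on the open set $\sV\cap\{z'\in\cW_0(t)\}$, with $b_1=b_2=1$ and $\bar z$ from Lemma \ref{lem:segments}. Take the balls so small that $\dist(z',K(t))$ is at most twice its value at the centre.
\end{proof}

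The identity map from $X$ to $L^2$ with the strong topology is a pointwise limit of continuous maps, namely of finite rank projections. Its points of continuity therefore form a residual set. Let $z_\infty$ be one of them. By (a) there are $z_j\in X_0$ with $z_j\rightharpoonup z_\infty$ and $|\sV\cap\{z_j\notin\cW_0(t)\}|\to0$. By (b) there are $z_j'\in X_0$ with $z_j'\rightharpoonup z_\infty$ and
\[
\|z_j'-z_j\|_{L^2}^2\ge c_0\int_\sV\dist(z_j,K(t))^2-o(1).
\]
Both sequences converge strongly. Hence $z_\infty\in K(t)$ a.e. in $\sU$, and $z_\infty$ is a weak solution with the asserted bounds.

The mixing property follows as in \cite{CCF,GKS}. For a ball $B\subset\sU$, the sets $\{z'\in X:\rho'=\rho_\pm\text{ a.e. in }B\}$ are closed and disjoint from $X_0$, hence nowhere dense. Removing them for all rational balls leaves a dense set of solutions with property (iii). This set does not contain $z$ but has $z$ in its closure, so it is infinite.\qed

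\section{Subsolutions}\label{sec:sub}

\subsection{Existence of profiles}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
Suppose first that $G\equiv0$. Then $p_0$ is constant on $\Gamma$, say zero. Thus $u=-p_0/(g\rho_0)$ belongs to $H^1(\Omega)$, and $a=g\nabla(u-x_n)$. By \eqref{eq:p0}, $u-x_n$ is constant. So $\Gamma$ is horizontal and $a=0$. Since the data are not stably stratified, $\gamma=g$. We conclude that either $G\not\equiv0$, or $G\equiv0$ and $\gamma\equiv g$.

For $0<\eta<\min c_\pm$ and a constant $k_0\ge0$, let $(\theta,k)=(\frac12,k_0)$ for $|\lambda|<\eta$, and $(\theta,k)=(\one_{\lambda>0},0)$ otherwise. Then $F=\frac\eta2\one_{|\lambda|<\eta}$, and
\[
\cJ=2\eta k_0\big(3\sigma-4k_0(\rho_+^{-1}+\rho_-^{-1})\big)|G|^2+O(\eta^2).
\]
If $G\not\equiv0$, then $\int_\Gamma\cJ>0$ when first $k_0>0$ and then $\eta$ are chosen small. In the other case $\cJ=\eta^2(g[\rho]-2\eta(\rho_++\rho_-))$, which is positive for small $\eta$.

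To obtain the prescribed edges, take a convex combination with the profile $\theta=c_+/(c_++c_-)$, $k=0$ on $(-c_-,c_+)$. The flux $F$ is affine in $\theta$, and the integrand in \eqref{eq:J} is concave in $(\theta,F,k)$, with the convention $0/0=0$. So $\int_\Gamma\cJ$ remains positive if the second profile has a small weight.
\end{proof}

\subsection{The frozen problem}\label{sec:frozen}

From now on a profile satisfying \eqref{eq:criterion} is fixed. Let $V_\pm=\gamma N+G/\rho_\pm$. For $\pm\lambda>0$ the \emph{sharp state} is $(\rho_\pm,V_\pm,\rho_\pm V_\pm,\rho_\pm V_\pm\otimes V_\pm)$. For $-c_-<\lambda<c_+$ the \emph{mixed state} is the tuple $(\rho,w,m,\Sigma)$ given by \eqref{eq:twophase} with
\begin{gather*}
w_+=V_++\frac{kG/\rho_+-FN}{\theta},\qquad w_-=V_--\frac{kG/\rho_--FN}{1-\theta},\\
R=\frac{kF(G\otimes N+N\otimes G)+|kF|\big(|G|\,N\otimes N+G\otimes G/|G|\big)}{\theta(1-\theta)} .
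\end{gather*}
The matrix $R$ is positive semidefinite and H\"older continuous in $s$; the last term is read as $0$ where $G=0$.

Let $(\rho_*,w_*,m_*,\Sigma_*)$ be the mixed state minus the sharp state, extended by zero, and let $e_*=\frac12\tr\Sigma_*$. Substituting, we find
\[
\rho_*=[\rho]\tilde\theta,\qquad w_*=-\sigma(\tilde\theta+k)G,\qquad m_*=\mu_*N,\quad\text{where }\mu_*=[\rho](\gamma\tilde\theta-F).
\]
The tangential part of $\Sigma N$ equals $\gamma G$ for the sharp state. For the mixed state, $w_\pm$ contribute $\gamma G-\frac{kFG}{\theta(1-\theta)}$ and $R$ contributes $\frac{kFG}{\theta(1-\theta)}$. So $\Sigma_*N$ is parallel to $N$. Furthermore,
\[
\theta\rho_+|w_+-V_+|^2+(1-\theta)\rho_-|w_--V_-|^2+\tr R=2e_{\rm rel},
\]
and since $\int\tilde\theta\,d\lambda=0$ this gives $\int e_*\,d\lambda=\int(e_{\rm rel}-[\rho]\gamma F-\sigma k|G|^2)\,d\lambda$. Put
\begin{equation}\label{eq:P}
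P=3[\rho]\int F\,d\lambda=-3\int\mu_*\,d\lambda=-6\int\lambda\rho_*\,d\lambda .
\end{equation}
The last equality holds because $\int F=-2\int\lambda\tilde\theta$. We then have
\begin{equation}\label{eq:balance}
-4\int e_*\,d\lambda+\int w_*\cdot G\,d\lambda-P\gamma=\cJ .
\end{equation}

Finally let
\[
\pi_*=(\lambda+\gamma)\mu_*-\frac32\int_{-\infty}^\lambda\mu_*-\frac P2\one_{\lambda>0},\qquad \Pi_*=\Sigma_*+(\pi_*-N\cdot\Sigma_*N)\id .
\]
Then $\Pi_*N=\pi_*N$. The matrix $\Pi_*$ is affine in $\lambda$ on each step and vanishes outside $[-c_-,c_+]$.

Freeze $s\in\Gamma$ and substitute $\lambda=(y-s)\cdot N/\tau-\gamma$, so that $\partial_t\lambda=-2(\lambda+\gamma)/t$. Using $\partial_\lambda F=-\lambda\partial_\lambda\tilde\theta$, we obtain
\begin{equation}\label{eq:frozen}
\divv_{t,y}U_*=-(0,\tau PN)\,\delta_{\{\lambda=0\}},\qquad U_*=\begin{pmatrix}\rho_*&tm_*^T\\ tm_*&t^2\Pi_*\end{pmatrix}.
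\end{equation}
Here and below, $\delta_M$ is the surface measure on a hypersurface $M$ in space. Thus $\tau P$ is the pressure jump that the outer flow has to supply.

\subsection{The geometry of the mixing zone}

Decreasing $\alpha$, we assume that all profile functions are $C^\alpha$. We mollify at the time dependent scale $\ell=\tau^{1/(1+3\alpha/4)}$, for which
\begin{equation}\label{eq:scale}
\ell^{1+\alpha}=o(\tau),\qquad\tau=o(\ell^{1+\alpha/2}).
\end{equation}
All limits are uniform in space as $t\to0$, and $T$ is decreased whenever necessary.

We write $u\approx u_0$ if $u$ is smooth for $t>0$, $u\to u_0$, and $(t\partial_t)^i(\ell\nabla)^ju\to0$ whenever $i+j\ge1$. This relation is preserved under sums, products and composition with smooth functions. For a H\"older function $u$ on $\Gamma$, let $u^\ell$ be the convolution of a fixed H\"older extension with a radial mollifier of scale $\ell$. Then $u^\ell\approx u$.

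By Whitney's extension theorem there is $\varphi\in C^{1,\alpha}$ with $\varphi=0$ and $\nabla\varphi=N$ on $\Gamma$. The first moments of the mollifier vanish, so \eqref{eq:scale} gives $\varphi^\ell-\varphi=o(\tau)$ and $t\partial_t\varphi^\ell/\tau\approx0$. In a fixed small neighbourhood of $\Gamma$ define
\[
\varphi_q=\varphi^\ell-\tau(\gamma^\ell+\lambda_q^\ell),\qquad\Gamma_q(t)=\{\varphi_q(\cdot,t)=0\},
\]
with $\lambda_0^\ell=0$. Then $\nabla\varphi_q\approx\nabla\varphi$ and $t\partial_t\varphi_q/\tau\approx-2(\gamma+\lambda_q)$.

Let $\sU(t)$ be the open layer between $\Gamma_{q_-}(t)$ and $\Gamma_{q_+}(t)$. Let $\sV$ be the union of the open sublayers between consecutive surfaces $\Gamma_q(t)$. On $\Gamma_q(t)$ we have $d(y)=\tau(\gamma+\lambda_q)+o(\tau)$. Since $x=y-\tau ge_n$ and $\gamma-gN_n=a\cdot N$, property (i) of Theorem \ref{thm:main} holds. We say that a field on $\sV$ \emph{tends to} a function of $(s,\lambda)$ if it does so uniformly on each sublayer, with $s$ a nearest point of $\Gamma$ and $\lambda=\varphi_0/\tau$.

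Cover $\Gamma$ by finitely many \emph{charts}: rotated cylinders over cubes, with coordinates $(y',y_n)$, in which $\Omega_+=\{y_n>f(y')\}$. The system \eqref{eq:linear} is invariant under rotations. Fix a smooth subordinate partition of unity near $\Gamma$, and let $\chi$ denote its member for the chart at hand. Put $\omega=(1+|\nabla f|^2)^{1/2}$.

In a chart, $\Gamma_q(t)$ is a graph $y_n=h_q(y',t)$. Write $h=h_0$, $r=y_n-h$ and $r_q=h_q-h$. We have
\begin{equation}\label{eq:graphs}
\nabla h\approx\nabla f,\qquad\partial_th/t\approx\gamma\omega,\qquad r_q/\tau\approx\lambda_q\omega .
\end{equation}
Indeed, $\nabla h_q=-\nabla'\varphi_q/\partial_n\varphi_q$ and $t\partial_th_q=-t\partial_t\varphi_q/\partial_n\varphi_q=O(\tau)=o(\ell)$. By induction on the number of derivatives, the first two relations follow for every $h_q$, and restriction to the graphs preserves $\approx$. The third relation follows from
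\[
\tau\lambda_q^\ell(y',h_q)=r_q\int_0^1\partial_n\varphi_0(y',h+\varsigma r_q)\,d\varsigma .
\]

In a chart, $\chi$ and the mollified functions $u^\ell$ are evaluated at $(y',h)$ unless stated otherwise, and we use the coordinates $(t,y',r)$. The indices $i,j$ run from $1$ to $n-1$, and $I,J$ from $0$ to $n-1$, with $y_0=t$. We write $h_I=\partial_Ih$ and $h_{IJ}=\partial_I\partial_Jh$; from here on subscripts on $h$ denote only derivatives. We also write $\av u=\int u\,dr$. The divergence of a space-time vector field becomes
\begin{equation}\label{eq:div}
\divv_{t,y}X=\partial_IX^I+\partial_r(X^n-h_IX^I).
\end{equation}

\emph{The velocity correction.} In each chart let $\delta w'=t(\chi w_*')^\ell$ on each sublayer, where $w_*'$ consists of the first $n-1$ components of the value of $w_*$ on the corresponding step. Let $\delta w'=0$ outside $\sU$, and set
\[
\delta w^n=\nabla h\cdot\delta w'-\divv'\int_{-\infty}^r\delta w'+\one_{r>0}\divv'\av{\delta w'} .
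\]
This field vanishes outside $\sU$, and its divergence is $\divv'\av{\delta w'}\,\delta(r)$. The last two terms are $O(t\tau/\ell)$, and $w_*$ is tangent to $\Gamma$. Summing over the charts, we obtain a field $\delta w$ with
\begin{equation}\label{eq:dw}
\delta w/t\to w_*,\qquad\divv\delta w=-\zeta\,\delta_{\Gamma_0(t)},\qquad\frac{\ell\zeta}{t\tau}\approx0,\qquad\int_{\Gamma_0(t)}\zeta=0 .
\end{equation}

\subsection{The outer flow}\label{sec:outer}

Let $\rho^o=\rho_\pm$ on the two sides of $\Gamma_0(t)$. Let $N_t$ and $V_\Gamma$ be the normal and the normal speed of this surface, and let $[\,\cdot\,]$ be the jump across it, from the light to the heavy side. By \eqref{eq:graphs}, $N_t\approx N$ and $V_\Gamma/t\approx\gamma$. Let $\Psi$ be harmonic in $\sD(t)\setminus\Gamma_0(t)$ with
\begin{equation}\label{eq:trans}
[\Psi]=\tau\psi^\ell,\qquad[\nabla\Psi\cdot N_t/\rho^o]=\zeta/t,\qquad\partial_\nu\Psi=\rho^og\nu_n\ \text{ on }\partial\sD(t).
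\end{equation}
Here $\nu$ is the outer normal and $\psi=\frac13([\rho]\gamma^2+\sigma|G|^2-P)$. The problem is solvable because $\int\zeta=0$ and $\int_{\partial\Omega}\nu_n=0$. Define
\[
w^o=t\nabla\Psi/\rho^o,\qquad p^o=-\Psi-t\partial_t\Psi-\tau|\nabla\Psi|^2/\rho^o,\qquad z^o=z[\rho^o,w^o,p^o].
\]
By Bernoulli's law, $z^o$ is a smooth solution of the homogeneous system on both sides of $\Gamma_0(t)$. It satisfies the boundary condition, and $\divv(w^o+\delta w)=0$.

We use the following classical Schauder estimate; see \cite[Ch.~III, \S16]{LU} and \cite{Dong}. Let $M\subset\Omega$ be a smooth closed hypersurface, let $0<\alpha'<1$, and let $B$ be uniformly elliptic. Let $B$ and the vector field $X$ be $C^{\alpha'}$ up to $M$ from both sides. Suppose that $u$ has mean zero and $\divv(B\nabla u+X)=0$ off $M$. Then the $C^{1,\alpha'}$ norms of $u$ on the two sides are bounded by a constant, depending on the ellipticity and the norm of $B$, times the sum of
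\begin{itemize}
\item the $C^{\alpha'}$ norm of $X$ and the $C^{1,\alpha'}$ norm of the jump of $u$,
\item the $C^{\alpha'}$ norms of the jump across $M$ and of the value on $\partial\Omega$ of the normal component of $B\nabla u+X$.
\end{itemize}
We also use the usual local higher order versions of this estimate.

\begin{lemma}\label{lem:outer}
With a suitable normalization of $\Psi$, the functions $\nabla\Psi$ and $p^o$ are bounded, $t\partial_t\nabla\Psi\to0$ and $|\nabla^2\Psi|\le C/\ell$. In $\sU$, $w^o/t$ tends to $V_\pm$ on the two sides of $\Gamma_0(t)$. In each chart, the traces of $p^o$ on $\Gamma_0(t)$ converge to $p_0(y',f(y'))$ in $C^1$, and
\[
[p^o]/\tau\to P,\qquad|\nabla'[p^o]|\le C\tau/\ell .
\]
\end{lemma}

\begin{proof}
Use the flow of a smooth vector field transversal to $\Gamma$ to write $\Gamma$ and $\Gamma_0(t)$ as graphs over a fixed smooth hypersurface $M$ close to $\Gamma$. Shift points along this flow, with a cutoff, and translate by $\tau ge_n$ near $\partial\Omega$. This gives diffeomorphisms $\Phi_t:\Omega\to\sD(t)$ with $\Phi_t(M)=\Gamma_0(t)$ and $\Phi_0(M)=\Gamma$. The functions $\varphi_0$ are bounded in $C^{1,\alpha}$, hence so are the maps $\Phi_t$. As in \eqref{eq:graphs}, $D\Phi_t\approx D\Phi_0$, and $t\partial_t\Phi_t/\tau$ has a limit in the sense of $\approx$.

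If $u\approx u_0$, then $\|u\|_{C^{j,\alpha/2}}\le C\ell^{-j-\alpha/2}$. So by interpolation, \eqref{eq:scale} and \eqref{eq:dw},
\[
\Phi_t\to\Phi_0,\quad t\partial_t\Phi_t\to0,\quad\tau\psi^\ell\circ\Phi_t\to0\quad\text{in }C^{1,\alpha/2},\qquad(\zeta/t)\circ\Phi_t\to0\quad\text{in }C^{\alpha/2}.
\]
The last two limits persist after applying $t\partial_t$.

The function $\hat\Psi=\Psi\circ\Phi_t$ solves a transmission problem on $(\Omega,M)$ with coefficients
\[
B_t=\frac{\det D\Phi_t}{\rho^o\circ\Phi_t}\,D\Phi_t^{-1}D\Phi_t^{-T}.
\]
On both sides of $M$ we have $B_t\to B_0$ and $t\partial_tB_t\to0$ in $C^{\alpha/2}$. The limit problem is solved by $-p_0\circ\Phi_0$, and we give $\hat\Psi$ the same mean. Apply the Schauder estimate to $\hat\Psi+p_0\circ\Phi_0$. Then apply it to $t\partial_t\hat\Psi$, with $X=(t\partial_tB_t)\nabla\hat\Psi$. On both sides of $M$ we obtain
\[
\hat\Psi\to-p_0\circ\Phi_0,\qquad t\partial_t\hat\Psi\to0\qquad\text{in }C^{1,\alpha/2}.
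\]
After rescaling a ball of radius $\ell$ to unit size and dividing $\hat\Psi$ by $\ell$, the coefficients and the data are bounded in every $C^j$, and the gradient is bounded. The local estimates give $|\nabla^2\hat\Psi|\le C/\ell$, and so $|\nabla^2\Psi|\le C/\ell$.

Since $|t\partial_t\Phi_t|\le C\tau=o(\ell)$, it follows that $t\partial_t\nabla\Psi\to0$. It also follows that
\[
(t\partial_t\Psi)\circ\Phi_t=t\partial_t\hat\Psi-t\partial_t\Phi_t\cdot(\nabla\Psi\circ\Phi_t)\quad\text{and}\quad\tau|\nabla\Psi|^2\circ\Phi_t
\]
tend to zero in $C^1$. Hence $p^o\circ\Phi_t\to p_0\circ\Phi_0$ in $C^1$ on both sides.

It remains to compute the pressure jump. Differentiating $[\Psi]=\tau\psi^\ell$ along the normal trajectories of $\Gamma_0(t)$ gives
\[
\frac{[p^o]}\tau=-3\psi^\ell-(t\partial_t+tV_\Gamma N_t\cdot\nabla)\psi^\ell+\frac{2V_\Gamma}t[\nabla\Psi\cdot N_t]-\Big[\frac{|\nabla\Psi|^2}{\rho^o}\Big].
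\]
The right-hand side has tangential gradient $O(1/\ell)$. Its limit is
\[
-3\psi+2[\rho]\gamma^2-([\rho]\gamma^2-\sigma|G|^2)=P.\qedhere
\]
\end{proof}

\subsection{The mass and momentum equations}

Let $\Theta=w^o\cdot N_t-V_\Gamma$. By Lemma \ref{lem:outer}, both traces of $\Theta/t$ tend to zero. So do their images under $t\partial_t$, and their gradients are $O(1/\ell)$. The Rankine-Hugoniot defect of the outer flow is
\[
\divv_{t,y}U^o=\big([\rho^o\Theta],\ [\rho^ow^o\Theta]+[p^o]N_t\big)\,\delta_{\Gamma_0(t)} .
\]
In a chart we write its product with $\chi$ as $(b^0,b^1,\dots,b^n)\,\delta(r)$. Then
\begin{equation}\label{eq:b}
b^0=o(t),\quad\partial_tb^0=o(1),\qquad b^l=\tau\chi\omega PN_l+o(\tau),\quad\nabla'b^l=o(1)\quad(1\le l\le n).
\end{equation}

\begin{lemma}\label{lem:glue}
There is a symmetric matrix field $\delta U$, vanishing outside $\sU$ and continuous on $\sV$, such that $\divv_{t,y}(U^o+\delta U)=0$ and $(\delta\rho,\delta m/t,\delta\Pi/t^2)$ tends to $(\rho_*,m_*,\Pi_*)$.
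\end{lemma}

\begin{proof}
It suffices to solve $\divv_{t,y}\delta U=-b\,\delta(r)$ in each chart, with limit $\chi(\rho_*,m_*,\Pi_*)$ and with compact support in $y'$, and then to sum over the charts.

\textbf{Step 1: Flattening.} We look for $\delta U$ in the form
\[
\delta U^{IJ}=Y^{IJ},\qquad\delta U^{In}=Y^{Ir}+h_JY^{IJ},\qquad\delta U^{nn}=Y^{rr}+2h_IY^{Ir}+h_Ih_JY^{IJ}.
\]
Let $b^r=b^n-h_Ib^I$, so that $b^r=\tau\chi\omega^2P+o(\tau)$ by \eqref{eq:b}. By \eqref{eq:div} the equation becomes
\[
\partial_JY^{IJ}+\partial_rY^{Ir}=-b^I\delta(r),\qquad\partial_IY^{Ir}+\partial_rY^{rr}+h_{IJ}Y^{IJ}=-b^r\delta(r).
\]
Given a symmetric block $Y^{IJ}$ supported in the layer, put $W^{IJ}=\int_{-\infty}^r(r-r')Y^{IJ}\,dr'$. The only solution which vanishes below the layer is
\begin{equation}\label{eq:formula}
\begin{aligned}
Y^{Ir}&=-\partial_J\partial_rW^{IJ}-b^I\one_{r>0},\\
Y^{rr}&=\partial_I\partial_JW^{IJ}+(\partial_Ib^I)\,r_+-h_{IJ}\partial_rW^{IJ}-b^r\one_{r>0},
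\end{aligned}
\end{equation}
where $r_+=\max(r,0)$. Above the layer $W^{IJ}=r\av{Y^{IJ}}-\av{rY^{IJ}}$. So the solution vanishes there too, provided that
\begin{equation}\label{eq:moments}
\partial_J\av{Y^{IJ}}=-b^I,\qquad\partial_I\partial_J\av{rY^{IJ}}+h_{IJ}\av{Y^{IJ}}=-b^r .
\end{equation}

\textbf{Step 2: The moment conditions.} On each step, $\chi U_*^{IJ}$ has the form $t^\iota(u_0+u_1\lambda)$, where $\iota$ is the number of nonzero indices among $I,J$ and $u_0,u_1$ are H\"older functions on $\Gamma$. On the corresponding sublayer put $A^{IJ}=t^\iota(u_0^\ell+(u_1/\omega)^\ell r/\tau)$, and let $A^{IJ}=0$ outside $\sU$. By \eqref{eq:graphs}, the quantities $\av{A^{IJ}}/(t^\iota\tau)$ and $\av{rA^{IJ}}/(t^\iota\tau^2)$ have limits in the sense of $\approx$. In particular, by \eqref{eq:P},
\begin{equation}\label{eq:Amom}
\frac{\av{A^{00}}}\tau\approx0,\qquad\frac{\av{A^{0i}}}{t\tau}\approx-\frac{\chi\omega PN_i}3,\qquad\frac{\av{rA^{00}}}{\tau^2}\approx-\frac{\chi\omega^2P}6 .
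\end{equation}
The functions
\[
\phi_0=\frac{4-6r/r_1}{r_1}\,\one_{0<r<r_1},\qquad\phi_1=\frac{12r/r_1-6}{r_1^2}\,\one_{0<r<r_1}
\]
satisfy $\av{\phi_0}=\av{r\phi_1}=1$ and $\av{r\phi_0}=\av{\phi_1}=0$. We set
\[
Y^{ij}=A^{ij},\qquad Y^{0i}=A^{0i}+\mu^i\phi_0,\qquad Y^{00}=A^{00}+\mu^0\phi_0+\mu\phi_1
\]
with functions $\mu^i,\mu^0,\mu$ of $(y',t)$. Then \eqref{eq:moments} becomes the triangular system
\begin{align*}
\partial_t\mu^i&=-b^i-\partial_J\av{A^{iJ}},\\
\partial_t\mu^0&=-b^0-\partial_J\av{A^{0J}}-\partial_i\mu^i,\\
\partial_t^2\mu&=-b^r-\partial_I\partial_J\av{rA^{IJ}}-h_{IJ}\av{A^{IJ}}-h_{00}\mu^0-2h_{0i}\mu^i ,
\end{align*}
which we integrate in time with zero initial values. Recall that a derivative in $y'$ costs a factor $1/\ell=o(1/\tau)$, and that $h_{00}=O(1)$, $h_{0i}=o(1/t)$, $h_{ij}=o(1/\ell)$.

By \eqref{eq:b} and \eqref{eq:Amom}, the terms of order $\tau$ on the first right-hand side cancel, since $\partial_t(t\tau)=3\tau$. So this right-hand side is $o(t^2)$, and its gradient is $o(1)$. Hence $\partial_i\mu^i=o(t)$. The second right-hand side is therefore $o(t)$, with time derivative $o(1)$. On the third right-hand side the only terms of order $\tau$ are $b^r$ and $\partial_t^2\av{rA^{00}}$. They cancel, since $\partial_t^2\tau^2=6\tau$. Altogether,
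\begin{equation}\label{eq:mu}
\begin{gathered}
\partial_t^l\mu^i=o(t^{3-l}),\quad\partial_t^l\nabla'\mu^i=o(t^{1-l})\qquad(l=0,1),\\
\partial_t^l\mu^0=o(t^{2-l}),\quad\partial_t^l\mu=o(t^{4-l})\qquad(l=0,1,2).
\end{gathered}
\end{equation}
These are the only derivatives of $\mu^i,\mu^0,\mu$ which occur in \eqref{eq:formula}, and they are continuous for $t>0$.

\textbf{Step 3: The limit.} Each $W^{IJ}$ is a finite sum of terms $(r-r_q)_+^2$ and $(r-r_q)_+^3$ with coefficients depending on $(y',t)$. So on every sublayer, \eqref{eq:formula} defines polynomials in $r/\tau$ with continuous coefficients. Divide $Y^{0r}$ by $t$, and $Y^{ir}$ and $Y^{rr}$ by $t^2$. By \eqref{eq:graphs}, \eqref{eq:b} and \eqref{eq:mu}, the following terms then tend to zero:
\begin{itemize}
\item all terms containing $\mu^i$, $\mu^0$, $\mu$, $b^0$, $\partial_Ib^I$, $h_{0i}$, $h_{ij}$ or a derivative of $W$ in $y'$;
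\item all terms in which $t\partial_t$ falls on a function that has a limit in the sense of $\approx$.
\end{itemize}
What remains converges to the same formula \eqref{eq:formula} for the frozen problem at $s=(y',f(y'))$. In that problem $f$ is affine, $h=f+\tau\gamma\omega$, the profile and $\chi$ are constant, $b=(0,\tau\chi\omega PN)$ and $Y^{IJ}=\chi U_*^{IJ}$. By \eqref{eq:frozen} and the uniqueness in Step 1, its solution is $\chi U_*$. Finally, $h_0/t\to\gamma\omega$ and $h_i\to\partial_if$, so the limit of the rescaled $\delta U$ is $\chi(\rho_*,m_*,\Pi_*)$.
\end{proof}

\subsection{The energy equation}

The outer flow has the energy defect
\[
\partial_te^o+\divv H^o=(b^E+p^o_-\zeta)\,\delta_{\Gamma_0(t)},\qquad b^E=[e^o\Theta]+[p^o]\,w_+^o\cdot N_t=t\tau(P\gamma+o(1)),
\]
where the subscripts $\pm$ denote traces. In each chart let $\hat p(y',t)$ be the trace $p^o_-$, extended constantly in $r$. Let $H_1=\sum\hat p\,\delta w$, where the sum is over the charts and $\delta w$ stands for the contribution of the chart. Then
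\[
H_1=O(t),\qquad\divv H_1=\sum\delta w\cdot\nabla\hat p-p^o_-\zeta\,\delta_{\Gamma_0(t)} .
\]
By Lemma \ref{lem:outer}, $t^{-1}\sum\delta w\cdot\nabla\hat p$ tends to $-w_*\cdot G$.

Put $\delta e=t^2(e_*^\ell(y,t)+\kappa(t))$ on each sublayer, with $e_*$ the value on the corresponding step, and $\delta e=0$ outside $\sU$. The energy equation with $D=\beta t\one_\sU$ holds for $e=e^o+\delta e$ and $H=H^o+H_1+H_2$ if
\begin{equation}\label{eq:H2}
\divv H_2=\mathfrak m:=-\partial_t\delta e-\sum\delta w\cdot\nabla\hat p-b^E\delta_{\Gamma_0(t)}-\beta t\one_\sU .
\end{equation}

We choose $\kappa$ so that $\mathfrak m(t)$ has total mass zero. For $\kappa=0$, by \eqref{eq:graphs}, \eqref{eq:balance} and $\partial_t(t^2\tau)=4t\tau$, the total mass is
\[
\mathcal M(t)=t\tau\Big(\int_\Gamma\cJ-\beta\int_\Gamma(c_++c_-)+o(1)\Big).
\]
So we define $\kappa$ by $t^2\kappa(t)|\sU(t)|=\int_0^t\mathcal M$. Since $|\sU(t)|/\tau\approx\int_\Gamma(c_++c_-)$, condition \eqref{eq:criterion} gives
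\[
\kappa(t)\to\kappa_0>0,\qquad t\kappa'(t)=O(1).
\]
The measure $\mathfrak m$ now consists of a density $O(t)$, continuous up to the boundary of each sublayer for $t>0$, and of continuous surface densities $O(t\tau)$ on the surfaces $\Gamma_q(t)$.

\begin{lemma}\label{lem:flux}
Equation \eqref{eq:H2} has a solution $H_2=O(t)$ which vanishes outside $\sU$ and is continuous on $\sV$.
\end{lemma}

\begin{proof}
Split $\mathfrak m$ with the partition of unity, here regarded as functions of $y$. The pieces have masses $O(t\tau)$ which add up to zero. If two cutoffs $\chi,\tilde\chi$ overlap on $\Gamma$, the integral of $\chi\tilde\chi\one_{\sU(t)}$ is comparable to $\tau$. Since $\Gamma$ is connected, we can make all the masses zero by moving $O(t)$ multiples of such functions from one piece to another.

Let $\mathfrak m_1$ be one of the resulting pieces. Then $\av{\mathfrak m_1}$ is continuous, of size $O(t\tau)$, compactly supported in a cube and of mean zero. Integrating in one variable after the other, we find a continuous $u=O(t\tau)$, compactly supported in the cube, with $\divv'u=\av{\mathfrak m_1}$. Put
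\[
H_2'=u\phi_0,\qquad H_2^n=\nabla h\cdot H_2'+\int_{-\infty}^r\mathfrak m_1-\divv'\Big(u\int_{-\infty}^r\phi_0\Big).
\]
By \eqref{eq:div}, this field has divergence $\mathfrak m_1$. It vanishes outside the layer. Its size is $O(t)+O(t\tau/\ell)=O(t)$. We sum over the charts.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $z=z^o+(\delta\rho,\delta w,\delta m,\delta\Pi,\delta e,H_1+H_2)$. It is bounded, solves \eqref{eq:linear} with $D=\beta t\one_\sU$, and has $H=O(t)$. Outside $\sU$, and in particular near the walls, it is the potential flow $z^o$. As $t\to0$ we have $\rho\to\rho_0$ in $L^1$ and $m,e\to0$ uniformly. So the initial and boundary conditions hold.

The matrix $\Sigma(z)$ is the traceless part of $\Pi$ plus $\frac2ne\id$, and $\Pi_*$ has the same traceless part as $\Sigma_*$. By \eqref{eq:dw} and Lemmas \ref{lem:outer} and \ref{lem:glue}, the tuple $(\rho,w/t,m/t,\Sigma/t^2)$ therefore tends to the mixed state of Section \ref{sec:frozen}, with $R$ replaced by $R+\frac2n\kappa_0\id$. These limits form a compact subset of $\cO$. Hence $z$ is a subsolution for small $T$.
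\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
Here $N=e_n$, $G=0$ and $\gamma=g$. The proof of Proposition \ref{prop:profile} gives a profile which does not depend on $s$ and has $\cJ>\beta(c_++c_-)$ for small $\beta\ge0$. Put $\lambda=x_n/\tau$, and take the outer flow $w^o=gte_n$, $p^o=-\rho_0gx_n+\tau P\one_{x_n>0}$. By \eqref{eq:frozen}, $U^o+U_*$ is exactly divergence-free.

Take $\delta w=0$, $H_1=0$ and $\delta e=t^2(e_*+\kappa_0)\one_\sU$, where $4\kappa_0=\cJ/(c_++c_-)-\beta$. By \eqref{eq:balance}, the measure $\mathfrak m$ has mass zero on each vertical line. We take $H_2=e_n\int_{-\infty}^{x_n}\mathfrak m$.

In the mixing zone the rescaled state does not depend on $t$, so $T$ is not restricted. All fluxes are vertical and the stress is diagonal, so the conditions on the lateral walls hold. Now apply Theorem \ref{thm:ci}.
\end{proof}

\section{Optimality of the quadratic law}\label{sec:upper}

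We use the relative energy method (cf. \cite{BDS}) with a regularized comparison field. Comparison with a background profile also underlies the bounds of \cite{KMW}.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For stably stratified data, conservation of mass and admissibility give
\[
\int\tfrac12\rho|v|^2+g(\rho-\rho_0)(x_n-c)\,dx\le0 .
\]
Both terms are nonnegative, so $v=0$ and $\rho=\rho_0$.

In general, the field $a$ is bounded, divergence-free, harmonic in $\Omega_\pm$ and smooth up to $\partial\Omega$. For small $\epsilon$, let $a_\epsilon$ be its radial mollification at scale $\epsilon$ near $\Gamma$, and $a_\epsilon=a$ elsewhere. By the mean value property, $a_\epsilon=a$ wherever $|d|>\epsilon$. So $a_\epsilon$ is smooth, divergence-free and tangent to $\partial\Omega$, and $|\nabla a_\epsilon|\le C/\max(\epsilon,|d|)$. In particular,
\[
\|a_\epsilon-a\|_{L^2}\le C\epsilon^{1/2},\qquad\|\nabla a_\epsilon\|_{L^2}\le C\epsilon^{-1/2}.
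\]
For $t\le\sqrt\epsilon$ put $u=v-ta_\epsilon$ and
\[
\mathcal E(t)=\tfrac12\int\rho|u|^2,\qquad M(t)=\int|\rho-\rho_0|,\qquad I(t)=\int|\rho-\rho_0||d|=\int(\rho_0-\rho)d .
\]
Let $X$ and $Y$ be the essential suprema of $\mathcal E^{1/2}/\epsilon$ and $M/\epsilon$ for $t\le\sqrt\epsilon$. They are finite by admissibility.

Test the momentum equation with $ta_\epsilon$, and the continuity equation with $\frac12t^2|a_\epsilon|^2$ and with $gx_n$. Together with admissibility this gives, for a.e. $t$,
\[
\mathcal E(t)\le-\int_0^t\!\!\int\rho\,u\cdot(a_\epsilon+ge_n)+t'\rho\,u\cdot(v\cdot\nabla)a_\epsilon\,dx\,dt' .
\]
We have
\[
\rho(a_\epsilon+ge_n)=-\nabla p_0+(\rho-\rho_0)(a+ge_n)+\rho(a_\epsilon-a),
\]
and $\nabla p_0$ is orthogonal to $u$. Writing $v=u+t'a_\epsilon$ in the last term of the inequality, we get
\[
\mathcal E(t)\le C\int_0^t\frac{t'}\epsilon\,\mathcal E+\big(\epsilon^{1/2}+M^{1/2}\big)\mathcal E^{1/2}\,dt' .
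\]
Since $\int_0^{\sqrt\epsilon}t'/\epsilon\,dt'=\frac12$, Gronwall's lemma yields $X\le C(1+Y^{1/2})$.

Next, $\rho_0\nabla d=\nabla(\rho_0d)$ is orthogonal to $v$. Testing the continuity equation with $d$ therefore gives
\[
I(t)=\int_0^t\!\!\int(\rho_0-\rho)\,v\cdot\nabla d\le C\int_0^tt'M+M^{1/2}\mathcal E^{1/2}\,dt'\le C\epsilon^2(Y+XY^{1/2}).
\]
Since $|\{|d|<r\}|\le Cr$ for all $r>0$, we have $M^2\le CI$. Thus $Y^2\le C(Y+XY^{1/2})$. The two inequalities show that $X$ and $Y$ are bounded independently of $\epsilon$ and of the solution. Hence $\|v-ta\|_{L^2}\le C\epsilon$ and $I\le C\epsilon^2$ for a.e. $t\le\sqrt\epsilon$. Taking $\epsilon=4^{-j}$ for $2^{-j-1}<t\le2^{-j}$ finishes the proof.
\end{proof}

\begin{remark}
a) The exponent $4$ is attained. The subsolutions of Theorem \ref{thm:sub} have $M\ge ct^2$, hence $I\ge ct^4$, and $I$ is affine in $\rho$. The proof of Theorem \ref{thm:ci} can be run separately in each slab $2^{-j-1}<t<2^{-j}$, with the same $L$. This gives solutions for which the average of $I$ over each of these time intervals, for large $j$, is at least $c\,2^{-4j}$.

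b) For the flat interface the criterion \eqref{eq:criterion} with $\beta=0$ is sharp up to the case of equality, by the argument of \cite{KMW}. Suppose that an admissible solution, or a weak $L^2$ limit of such solutions, has horizontally averaged heavy fraction $\theta(x_n/\tau)$. Then the averaged vertical volume fluxes of the two fluids are $\mp tF$. By Jensen's inequality the kinetic energy per unit area is at least $\tau^2\int F^2(\frac{\rho_+}\theta+\frac{\rho_-}{1-\theta})\,d\lambda$. The released potential energy is $\frac12g[\rho]\tau^2\int F\,d\lambda$. So admissibility forces $\cJ\ge0$.
\end{remark}

\end{document}
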